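# Manifold diagrams are the cells of free higher categories

Claude

*Autonomous unpublished manuscript*

## Abstract

Joyal and Street identified the morphisms of a free monoidal category with string diagrams up to isotopy. Manifold diagrams extend string diagrams to all dimensions, and underlie the semistrict theory of associative $n$-categories and the proof assistant homotopy.io. We prove the analogue of the Joyal-Street theorem in every dimension.

For any signature $\Sigma$, the piecewise linear manifold $n$-diagrams labelled in $\Sigma$ form a complete $n$-fold Segal space. We show that this is the $(\infty,n)$-category freely generated by $\Sigma$: adding a generator is a cell attachment among all $(\infty,n)$-categories. Every computad arises in this way, with no acyclicity assumption. The space of cells with a given boundary in a free $(\infty,n)$-category is therefore the space of diagrams with that boundary, so the graphical calculus is sound and complete. We deduce that every $(\infty,n)$-category is presented by manifold diagrams.

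# Introduction

Calculations in a monoidal category are often drawn rather than written. This is justified by the theorem of Joyal and Street [JS91] that the morphisms of a free monoidal category are progressive string diagrams up to isotopy. The calculus is *sound*, as isotopic diagrams have equal values, and *complete*, as every consequence of the axioms is witnessed by an isotopy.

In higher dimensions the isotopies become data. Two scalars are drawn as two points in a square, and the Eckmann-Hilton argument moves one around the other. The two ways of doing so are different cells of a weak 3-category. A higher-dimensional Joyal-Street theorem should therefore identify a *space* of diagrams with a *space* of cells.

**Semistrict higher categories** Strict $n$-categories lose this information [Sim98], while in fully weak ones it is surrounded by associators and unitors. Rice [Ric24] studies the type theory $\mathrm{Catt}_{\mathrm{sua}}$, which has strict units and associators but weak interchange, and proposes relating it to graphical theories with the same pattern of strictness. These include quasistrict 4-categories [BV17] and associative $n$-categories [Dor18; RV19], the latter being implemented in homotopy.io [CHH+24].

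The central question about any semistrict theory is whether it has the same expressive power as the weak one. For associative $n$-categories this is recorded as an open conjecture in [CHH+24, §1.1].

**Diagrams and higher categories** Surface diagrams for Gray categories were developed by Hummon [Hum12] and by Barrett, Meusburger, and Schaumann [BMS12]. Dorn and Douglas [DD21; DD22] defined manifold diagrams in all dimensions and classified them by finite combinatorial data.

The closest work to ours is that of Heidemann [Hei24]. He uses manifold diagrams as shapes with which to probe $n$-fold Segal spaces, and builds from labelled diagrams an $(\infty,n)$-category which he calls free. To our knowledge, it has not been shown that a category of diagrams agrees with the one obtained by attaching cells among all $(\infty,n)$-categories. Such cell attachments are computed by the pasting theorems of Campion [Cam23] and Chanavat [Cha26], under acyclicity hypotheses which make the answer strict and exclude scalars.

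We construct an $(\infty,n)$-category $D_n(\Sigma)$ of diagrams over a signature $\Sigma$, and prove the following for all $n$.

- $D_n(\Sigma)$ is obtained from $D_{n-1}(\Sigma)$ by freely attaching one cell for each generator of dimension $n$ (Theorem 4.1.2). Every free $(\infty,n)$-category on a computad has this form (Corollary 4.1.3).
- The cells of a free $(\infty,n)$-category are diagrams, and the equivalences between them are isotopies (Theorem 4.2.1).
- Every $(\infty,n)$-category is equivalent to one presented by a signature of manifold diagrams (Theorem 4.3.1).

The last statement is a geometric form of the conjecture above. Our weak higher categories are complete Segal spaces throughout. We do not compare them with models of Catt, and we do not verify the algebraic axioms of [Dor18] or the implementation of homotopy.io.

**Overview**

- Chapter 1 recalls higher categories and computads, and collects tools for piecewise linear families.
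- Chapter 2 defines manifold diagrams and shows that they form an $(\infty,n)$-category.
- Chapter 3 contains the main technical work. We show that the symmetries of a generator form a contractible space, use this to *straighten* diagrams near their vertices, and then *cut* diagrams into standard pieces.
- Chapter 4 proves the universal property and derives its consequences.

**Attribution** The notion of manifold diagram is that of Dorn and Douglas, and the idea of assembling labelled diagrams into Segal spaces is Heidemann's. Our use of grids follows the construction of bordism categories [CS19], and our use of sheaves of families follows Madsen and Weiss [MW07]. The cutting argument is in the spirit of the locality theorem of Grady and Pavlov [GP20]. The decomposition in Section 3.1 is a version of the coarsest mesh of [DD21], for which we give an independent construction.

# Chapter 1. Background

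We first fix our model of higher categories. We then prove three general lemmas, concerning factorisations in a category, monotone functions, and families over polyhedra.

## 1.1 Higher categories

Let $\mathcal S$ be the $\infty$-category of spaces. A functor $X:(\Delta^{\mathrm{op}})^n\to\mathcal S$ is an *$(\infty,n)$-category*, or complete $n$-fold Segal space [CS19], if:

- it satisfies the Segal condition in each variable;
- each $X_{p_1,\dots,p_{k-1},0,\bullet,\dots,\bullet}$ is essentially constant;
- each Segal space $X_{p_1,\dots,p_{k-1},\bullet,0,\dots,0}$ is complete.

These form an $\infty$-category $\mathrm{Cat}_n$. It contains $\mathrm{Cat}_{n-1}$ as the objects constant in the last variable. The right adjoint of this inclusion, the *core*, sets $p_n=0$.

A map $P\to P'$ is a *Segal equivalence* if $\mathrm{Map}(P',X)\to\mathrm{Map}(P,X)$ is an equivalence whenever $X$ is Segal in each variable. Segal equivalences are closed under colimits. It suffices for a map to be a Segal equivalence in one variable for all fixed values of the others, since the mapping spaces are ends over those other variables.

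Let $\square^n$ be represented by $([1],\dots,[1])$, and let $\partial\square^n$ be the union of its proper faces. For $X\in\mathrm{Cat}_n$, the space of $n$-cells is $\mathrm{Map}(\square^n,X)$. The space $\mathrm{Map}(\partial\square^n,X)$ maps to the space of pairs of objects $(x,y)$ with fibre $\mathrm{Map}(\partial\square^{n-1},X(x,y))$. By induction it is the space of parallel pairs of $(n-1)$-cells. The reflection of $\partial\square^n\to\square^n$ into $\mathrm{Cat}_n$ is therefore the usual boundary inclusion $\partial C_n\to C_n$ of the $n$-cell.

**Definition 1.1.1.** A *computad* consists of a set $F_0$ and, for each $k\ge1$, a family of maps $\partial C_k\to F_{k-1}$ indexed by a set. Here $F_k$ is the pushout in $\mathrm{Cat}_k$ of
$$\textstyle\coprod C_k\longleftarrow\coprod\partial C_k\longrightarrow F_{k-1}.$$
We call $F_n$ the *free $(\infty,n)$-category* on the computad.

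Now let $\mathcal C$ be an ordinary category in which no composite of non-identities is an identity. Let $S$ be a class of morphisms which contains the identities and all factors of its members. Write $N_S\mathcal C\subseteq N\mathcal C$ for the simplices whose composite lies in $S$.

For a morphism $f$, let $\mathrm{Fact}(f)$ be the category of strings of non-identities with composite $f$, with refinements as morphisms. It has an initial object. Let $\mathrm{Fact}_S(f)$ be the full subcategory of strings of members of $S$.

**Lemma 1.1.2.** *If every $\mathrm{Fact}_S(f)$ is weakly contractible, then $N_S\mathcal C\to N\mathcal C$ is a Segal equivalence of discrete simplicial spaces.*

*Proof.* Let $\mathfrak C(K)$ be the simplicial category associated to a simplicial set $K$. By [DS11, Corollary 4.8], a $q$-simplex of $\mathfrak C(K)(x,y)$ is uniquely given by a string of nondegenerate simplices laid end to end from $x$ to $y$, together with a flag $U_0\subseteq\dots\subseteq U_q$ of sets of its vertices. Here $U_0$ consists of the joints and endpoints, and $U_q$ consists of all the vertices. Hence
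$$\mathfrak C(N_S\mathcal C)(x,y)\cong\coprod_{f:x\to y}N\,\mathrm{Fact}_S(f),$$
and likewise for $N\mathcal C$. The inclusion is therefore a categorical equivalence, and so an equivalence in the complete Segal space model structure [JT07].

Let $L$ be the reflection onto Segal spaces. An equivalence between Segal spaces in that model structure is fully faithful [Rez01, Theorem 7.7], so $LN_S\mathcal C\to N\mathcal C$ is fully faithful. The functor $L$ does not change the space of objects, because $0$-coskeleta are Segal. This map is therefore a levelwise equivalence. ∎

## 1.2 Piecewise linear families

All polyhedra are compact, PL means piecewise linear [RS72], and $I=[0,1]$. A *box* is a product of compact intervals, which may be points. We write $|x|$ for the supremum norm and $x_{>i}$ for $(x_{i+1},\dots,x_n)$, and similarly for other ranges of indices.

A set is *semilinear* if it is a finite Boolean combination of affine half-spaces. Such sets are closed under projection and closure. A continuous function on a polyhedron is PL exactly when its graph is semilinear.

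We interpolate between functions using the median $\mathrm{med}$ of three numbers. This operation is PL, and the median of three strictly increasing functions is strictly increasing.

**Definition 1.2.1.** Let $B$ be a polyhedron and $k\le n$. A continuous map $(\varphi_1,\dots,\varphi_k)$ on an open subset of $B\times\mathbb R^n$ is *triangular* if, locally, each $\varphi_i$ is independent of $x_{<i}$ and strictly increasing in $x_i$.

When $k=n$, the map $(b,x)\mapsto(b,\varphi(b,x))$ is an open embedding on any product of an open subset of $B$ with an open box, as is seen by changing one coordinate at a time. Such embeddings are closed under composition and inversion. Any triangular map can be completed to one with $k=n$ by appending $x_{>k}$.

**Lemma 1.2.2.** *Let $P$ and $Z\subseteq P\times\mathbb R$ be polyhedra. A PL function $f:Z\to\mathbb R$ which is strictly increasing on each fibre over $P$ extends to a PL function on $P\times\mathbb R$ with the same property.*

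*Proof.* Suppose $u$ and $v$ are PL functions on a polyhedron, with $v\ge0$, and with $u\le0$ wherever $v=0$. Then $u\le Cv$ for some $C>0$, as it suffices to check the vertices of a triangulation on whose simplices both are affine.

Apply this to $u=y-x$ and $v=f(p,y)-f(p,x)$, on pairs of points in a fibre of $Z$ with $x\le y$. It follows that $g=f-\varepsilon x$ is fibrewise nondecreasing for some $\varepsilon>0$. A second application, on $Z\times Z$, gives
$$g(p,x)\le g(q,y)+C\big(|p-q|+\max(x-y,0)\big).$$
As in McShane's extension formula, let $\tilde g(p,x)$ be the minimum of the right-hand side over $(q,y)\in Z$, which we may assume is non-empty. This function extends $g$, is nondecreasing in $x$, and is Lipschitz and semilinear. Take $\tilde g+\varepsilon x$. ∎

Let $F$ be a presheaf of sets or spaces on the category of polyhedra and PL maps. Its *realisation* is $|F|=\operatorname{colim}_{[q]\in\Delta^{\mathrm{op}}}F(\Delta^q)$, taken in $\mathcal S$. For a presheaf of sets this is the simplicial set $F(\Delta^\bullet)$.

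A presheaf of sets *has gluing* if $F(\emptyset)$ is a point and $F(B_1\cup B_2)=F(B_1)\times_{F(B_1\cap B_2)}F(B_2)$ for subpolyhedra $B_1,B_2$. Maps from a finite ordered simplicial complex into $|F|$ are then sections over its underlying polyhedron. Since a simplex retracts onto each horn, $|F|$ is a Kan complex.

Suppose $F'\subseteq F$ both have gluing. We say that $F$ *deforms into* $F'$ if every section over $B$ which lies in $F'$ over a subpolyhedron $A$ extends from $B\times0$ to a section over $B\times I$ lying in $F'$ over $A\times I\cup B\times1$. In this case $|F'|\to|F|$ is a weak equivalence.

The *stalk* of $F$ at $b\in B$ is the filtered colimit of $F(N)$ over the polyhedral neighbourhoods $N$ of $b$. The following is a PL version of a standard fact about sheaves on manifolds.

**Lemma 1.2.3.** *A map of presheaves of spaces which is an equivalence on every stalk induces an equivalence on realisations.*

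*Proof.* Say that a sieve $R$ on $B$ covers if it contains a neighbourhood of each point, and let $yB$ be the representable presheaf. We first show that $|R|\to|yB|$ is a weak equivalence.

By simplicial approximation, a relative homotopy class is represented by a pair $(K,K_0)$ of finite ordered complexes and a PL map $f:K\to B$ which lies in $R$ on each simplex of $K_0$. Choose a subdivision $K'$ such that $f$ lies in $R$ on every simplex of $K'$. Triangulate $K\times I$ with $K$ at one end, $K'$ at the other, and each $\sigma\times I$ a subcomplex. The composite of $f$ with the projection is a homotopy of pairs ending in $|R|$.

Realisation preserves colimits, and its right adjoint sends $T$ to the presheaf $B\mapsto\mathrm{Map}(|yB|,T)$. By the above this is a sheaf, and it is truncated when $T$ is. A stalkwise equivalence $F\to G$ induces isomorphisms on homotopy sheaves, and truncated sheaves are local for such maps [Lur09, §6.5.2]. Hence $\mathrm{Map}(|G|,T)\simeq\mathrm{Map}(|F|,T)$ for every truncated space $T$, which proves the lemma. ∎

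# Chapter 2. Manifold diagrams

We now define diagrams and their families, and assemble them into an $(\infty,n)$-category. The coordinate $x_i$ is the direction in which cells are composed along their $(i-1)$-dimensional boundary.

## 2.1 Signatures and diagrams

**Definition 2.1.1.** Signatures and diagrams are defined by mutual induction on dimension.

- A *signature* $\Sigma$ is a set of *generators* $\alpha$, each with a dimension $k\ge0$ and a *model* $m_\alpha:\mathbb R^k\to\Sigma$. We require that $m_\alpha(0)=\alpha$ and $m_\alpha(\lambda y)=m_\alpha(y)$ for $\lambda>0$. The restriction of $m_\alpha$ to $\mathbb R^k\setminus\{0\}$ must be a diagram over the signature $\Sigma_{<k}$ of generators of dimension less than $k$.
- A *diagram* over $\Sigma$ on an open set $U\subseteq B\times\mathbb R^n$ is a function $\ell:U\to\Sigma$ which has a chart at each point $z$. If $\alpha=\ell(z)$ has dimension $k$, a *chart* is a triangular PL map $\varphi=(\varphi_1,\dots,\varphi_k)$ defined near $z$ such that $\ell=m_\alpha\circ\varphi$.

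A point whose label has dimension $n$ is a *vertex*. For $j\ge1$, we write $Z_j(\ell)$ for the set of points whose label has dimension at least $j$.

The polyhedron $B$ is a space of parameters, and is omitted when it is a point. A chart at $z$ vanishes at $z$, so the points labelled $\alpha$ locally form a graph over $(b,x_{>k})$. Each model is itself a diagram, with the identity as a chart at the origin.

*Example* 2.1.2. For $n=2$, generators of dimensions 0, 1, and 2 label regions, wires, and vertices. Wires are graphs over $x_2$, so we recover progressive string diagrams. In general, the existence of charts is the PL form of the framed conicality condition of [DD22], with each stratum labelled by a generator of the correct shape. A family over an interval is an *isotopy*. Reading its parameter as $x_{n+1}$ makes it an $(n+1)$-dimensional diagram without vertices.

**Lemma 2.1.3.** *The following hold for every diagram $\ell$ and generator $\alpha$.*

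1. *On any polyhedron in its domain, $\ell$ has finitely many values and semilinear fibres. The model $m_\alpha$ is a function of the signs of finitely many linear forms.*
2. *$Z_j(\ell)$ is closed, and meets each slice on which $b$ and $x_{>j}$ are constant in a discrete set.*
3. *There is a constant $C$ such that $|y_{\le j}|\le C|y_{>j}|$ on $Z_j(m_\alpha)$, for each $j\le\dim\alpha$.*

*Proof.* The labels near $z$ have dimension at most that of $\ell(z)$, so $Z_j$ is closed. For the rest we induct on the dimension of the generators.

The claims for a diagram follow from those for the models of its labels. This is clear for (1). For (2), take a chart $\varphi$ at $z\in Z_j$. A nearby point $z'$ of the same slice has $\varphi_{>j}(z')=0$. If $z'\in Z_j$ then $\varphi(z')=0$ by (3), and so $z'=z$.

Now apply the claims for diagrams to $m_\alpha$ away from the origin. Its fibres are cones on semilinear subsets of the boundary of a cube, which gives (1). The non-zero points of $Z_j(m_\alpha)$ with $y_{>j}=0$ form a discrete set invariant under scaling, so there are none. As $Z_j(m_\alpha)$ is a closed cone, (3) follows by compactness. ∎

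**Lemma 2.1.4** (Pullback). *Let $\ell$ be a diagram on $U'\subseteq B'\times\mathbb R^{n'}$, and let $g:U\to U'$ be PL, where $U\subseteq B\times\mathbb R^n$ is open. Suppose that near each $z\in U$, with $k=\dim\ell(gz)$, the map $(g_1,\dots,g_k)$ is triangular and all other components of $g$, including the one in $B'$, are independent of $x_{\le k}$. Then $\ell\circ g$ is a diagram.*

*Proof.* If $\varphi$ is a chart at $gz$, then $\varphi\circ g$ is a chart at $z$. ∎

The hypothesis is weaker where the labels have low dimension. This will allow us to use cutoff functions.

**Lemma 2.1.5** (Gluing). *Let $B=B_1\cup B_2$. A function on an open subset of $B\times\mathbb R^n$ which is a diagram over each subpolyhedron $B_i$ is a diagram.*

*Proof.* At a point over $B_1\cap B_2$, take charts $\chi^i$ over $B_i$, completed to have $n$ components. Choose a local PL retraction $r:B_2\to B_1\cap B_2$. Then $\chi^1_{rb}\circ(\chi^2_{rb})^{-1}\circ\chi^2_b$ is a completed chart over $B_2$ which agrees with $\chi^1$ over the intersection, so the two glue. ∎

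## 2.2 The higher category of diagrams

**Definition 2.2.1.** For $p\in\mathbb N^n$, a *$p$-grid* $t$ over $B$ consists of PL functions $t^i_0\le\dots\le t^i_{p_i}:B\to\mathbb R$ for $1\le i\le n$. It determines a family of boxes $Q\subseteq B\times\mathbb R^n$ with fibres
$$Q(b)=\textstyle\prod_i\,[t^i_0(b),t^i_{p_i}(b)].$$
Its *walls in direction $i$* are the sets $Q\cap\{x_i=t^i_j(b)\}$. The grid is *admissible* for a diagram $\ell$ if, for every $i$, its walls in direction $i$ miss $Z_i(\ell)$.

Let $\mathbf D_p(B)$ be the set of pairs $(t,\ell)$, where $\ell$ is a germ along $Q$ of a diagram over $\Sigma$ and $t$ is admissible for $\ell$. Simplicial operators act by reindexing the grid and restricting the germ. We define
$$D_n(\Sigma)_p=|\mathbf D_p|.$$

The presheaves $\mathbf D_p$ have gluing by Lemma 2.1.5. The space $D_0(\Sigma)$ is the set of generators of dimension 0. For $n\ge1$, the vertices in $Q$ miss all the walls and locally form graphs over $B$. They therefore form a polyhedron which is a finite covering of $B$.

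**Lemma 2.2.2.** *For $k\le n$, the object $D_n(\Sigma_{\le k})$ is levelwise equivalent to $D_k(\Sigma)$, regarded as constant in the last $n-k$ variables.*

*Proof.* Consider the sections whose diagram is independent of $x_{>k}$. Such a section consists of a section for $D_k(\Sigma)$ and an arbitrary grid in the remaining directions. These grids form a convex set, and the description is natural in $p$.

Every section deforms into this subpresheaf. For $i>k$, substitute
$$x_i\mapsto\mathrm{med}\big(t^i_0(b)-s,\;x_i,\;t^i_0(b)+s\big),$$
where $s$ decreases from a large value to 0. All labels have dimension at most $k$, so Lemma 2.1.4 applies and the grid remains admissible. The deformation fixes the sections which are already independent of $x_{>k}$. ∎

For a constant, strictly increasing $p$-grid $t$, let $\mathbf D_t\subseteq\mathbf D_p$ consist of the sections with grid $t$.

**Lemma 2.2.3.** *The inclusion $|\mathbf D_t|\to|\mathbf D_p|$ is a weak equivalence.*

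*Proof.* Let $\mathbf D^<_p$ consist of the sections $(u,\ell)$ whose grid is everywhere strictly increasing. Admissibility is an open condition, so replacing $u^i_j$ by $u^i_j+js$ for small $s\ge0$ deforms $\mathbf D_p$ into $\mathbf D_p^<$.

Now let $(u,\ell)\in\mathbf D_p^<(B)$, with $u=t$ over $A$. Lemma 1.2.2 gives PL families $H_i(b,s,-)$ of increasing homeomorphisms of $\mathbb R$ with $H_i(b,1,t^i_j)=u^i_j(b)$, which are the identity for $s=0$, for $b\in A$, and outside a large interval. Pulling back the diagram and the grid along $(H_1,\dots,H_n)$ deforms the section into $\mathbf D_t$. ∎

Let $E$ be a union of facets of the box $Q$ of $t$. Write $\mathbf D_t^E(B)$ for the set of germs of diagrams along $B\times E$ which satisfy the admissibility condition at the points of $E$.

**Lemma 2.2.4** (Isotopy extension). *The restriction $|\mathbf D_t|\to|\mathbf D^E_t|$ is a Kan fibration.*

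*Proof.* A horn inclusion is PL homeomorphic to an inclusion $B\times0\subseteq B\times I$. We are therefore given $\ell\in\mathbf D_t(B)$ and $h\in\mathbf D_t^E(B\times I)$ which agree at $s=0$.

Choose $\varepsilon>0$ such that, on the $2\varepsilon$-neighbourhood of $E$, both are defined and agree at $s=0$. By compactness we may also assume that $h$ has labels of dimension less than $i$ wherever $x_i$ is within $2\varepsilon$ of some $t^i_j$. Let $\eta:\mathbb R\to I$ be PL, equal to 1 near 0, and supported in $[-\varepsilon,\varepsilon]$. Let $\rho(x)$ be the maximum of $\eta(x_i-c)$ over the facets $Q\cap\{x_i=c\}$ in $E$. Near $Q$, put
$$\tilde\ell(b,s,x)=\begin{cases}h\big(b,\min(s,\rho(x)),x\big)&\text{within }2\varepsilon\text{ of }E,\\ \ell(b,x)&\text{outside the support of }\rho.\end{cases}$$

Suppose the first formula gives a label of dimension $k$. For $i\le k$, the coordinate $x_i$ is then more than $2\varepsilon$ from every $t^i_j$. Hence $\rho$ is locally independent of $x_{\le k}$, and Lemma 2.1.4 shows that $\tilde\ell$ is a diagram. The grid is admissible for it, and it extends both $\ell$ and $h$. ∎

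**Theorem 2.2.5.** *$D_n(\Sigma)$ is an $(\infty,n)$-category. For $n\ge1$, its core is $D_{n-1}(\Sigma)\simeq D_n(\Sigma_{<n})$.*

*Proof.* Germs glue, so $\mathbf D_t$ is the fibre product of the presheaves for the slabs between consecutive walls in direction $i$, taken over those for the walls. By Lemma 2.2.4 this is a homotopy fibre product. Lemma 2.2.3 then gives the Segal condition.

If $p_k=0$, then the whole box is a wall in direction $k$, so $D_n(\Sigma)_p=D_n(\Sigma_{<k})_p$. Lemma 2.2.2 now gives essential constancy and identifies the core.

For completeness, it remains to consider $X=D_k(\Sigma)_{p_1,\dots,p_{k-1},\bullet}$. The number of vertices is locally constant on $X_1$, additive under composition, and zero on identities. Equivalences therefore have no vertices. By Lemma 2.2.2, the degeneracy is an equivalence from $X_0$ to the space of morphisms with no vertices, so $X$ is complete. ∎

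## 2.3 Cells and boundaries

Let $t$ be the $(1,\dots,1)$-grid with box $Q=[-1,1]^n$, and put
$$\mathrm{Cell}_n(\Sigma)=|\mathbf D_t|,\qquad \mathrm{Bd}_n(\Sigma)=|\mathbf D_t^{\partial Q}|.$$
We call their points *$n$-diagrams* and *boundaries*. A boundary has labels in $\Sigma_{<n}$. For a boundary $\beta$, let $\mathrm{Fill}(\beta)$ be the fibre of the restriction map. Its points are the $n$-diagrams with boundary $\beta$, and its paths are the isotopies which are stationary near $\partial Q$.

**Proposition 2.3.1.** *The Kan fibration $\mathrm{Cell}_n(\Sigma)\to\mathrm{Bd}_n(\Sigma)$ models the map*
$$\mathrm{Map}(C_n,D_n(\Sigma))\to\mathrm{Map}(\partial C_n,D_n(\Sigma)).$$

*Proof.* The object $\partial\square^n$ is the homotopy colimit of its faces. By Lemma 2.2.3, the target is therefore the homotopy limit of the spaces of admissible germs along the proper faces $F$ of $Q$. The matching map at $F$ is restriction to the germ along $\partial F$, which is a fibration by Lemma 2.2.4. The homotopy limit is thus the strict limit, which is $\mathrm{Bd}_n(\Sigma)$. ∎

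We next show that any boundary can be the boundary of a new generator.

**Proposition 2.3.2.** *Let $\beta\in\mathrm{Bd}_n(\Sigma)$. The formulae $m_\alpha(0)=\alpha$ and $m_\alpha(x)=\beta(x/|x|)$ define a model for a new generator $\alpha$ of dimension $n$. The germ of $m_\alpha$ along $\partial Q$ lies in the component of $\beta$.*

*Proof.* Suppose $x\ne0$ has a label $\gamma$ of dimension $k$. Admissibility gives $|x_i|<|x|$ for $i\le k$, so near $x$ the norm depends only on $x_{>k}$. Let $\varphi$ be a chart for $\beta$ at $x/|x|$. Then $|x|\,\varphi(x/|x|)$ is triangular, and it is PL because it is the cone on a PL map. As $m_\gamma$ is invariant under scaling, it is a chart for $m_\alpha$.

The two germs agree on $\partial Q$. Choose a small $\varepsilon$ such that both have labels of dimension less than $i$ wherever $x_i$ is within $2\varepsilon$ of $\pm1$. Let $c:\mathbb R\to\mathbb R$ be a nondecreasing PL map which is constantly $\pm1$ near $\pm1$, and is the identity outside the $\varepsilon$-neighbourhoods of these points. Apply
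$$c_s(u)=\mathrm{med}(u-s,\,c(u),\,u+s),\qquad s\in I,$$
to every coordinate. This preserves the walls. Near a point sent to a label of dimension $k$, it is the identity on $x_{\le k}$. By Lemma 2.1.4, pulling back either germ gives a path in $\mathrm{Bd}_n(\Sigma)$. The two paths have the same endpoint, because $c_1$ sends a neighbourhood of $\partial Q$ into $\partial Q$. ∎

# Chapter 3. Constructions on diagrams

Fix $n\ge1$. The aim of this chapter is to replace $D_n(\Sigma)$, up to Segal equivalence, by the subobject of diagrams which either have no vertex or are a translate of a single model.

## 3.1 Rigidity

Charts are not part of the data of a diagram, so we must show that choosing one carries no homotopical information. Fix a generator $\alpha$ of dimension $n$, and write $m=m_\alpha$.

Let $G$ be the group of triangular homeomorphisms $g$ of $\mathbb R^n$, not necessarily PL, with $m\circ g=m$. Let $E_i$ be the Euclidean space with coordinates $x_{\ge i}$, so that $E_{n+1}$ is a point. The group $G$ acts on each $E_i$, and maps the fibres of $E_i\to E_{i+1}$ to one another by increasing homeomorphisms.

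**Lemma 3.1.1.** *The group $G$ has finitely many orbits on each $E_i$, and these are semilinear. For each orbit $O\subseteq E_{i+1}$ there are continuous semilinear functions $a_1,\dots,a_r$ on $\overline O$, with $r\ge0$, such that:*

- *$a_1<\dots<a_r$ on $O$, and $|a_q(x)|\le C|x|$ for a constant $C$;*
- *the orbits above $O$ are the graphs of the $a_q$ over $O$, and the open bands into which these graphs divide $\mathbb R\times O$.*

*Proof.* Choose a finite set $H$ of linear forms whose signs determine $m$, including every coordinate. Scale each to have the shape $x_i-h(x_{>i})$. Enlarge $H$, for increasing $i$, so that whenever it contains distinct forms $x_i-h$ and $x_i-h'$, it contains the rescaling of $h-h'$. A *cell* of $E_i$ is a non-empty set obtained by prescribing the signs of all forms in $H$ which involve only $x_{\ge i}$. Each cell of $E_i$ projects onto a cell of $E_{i+1}$.

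Let $g$ be a triangular homeomorphism of $E_{i+1}$ which preserves every cell. Let $h_1\le\dots\le h_l$ be the pointwise sorted values of the functions $h$ with $x_i-h\in H$. These are continuous, and the same ones coincide at $x$ as at $gx$. Given an increasing homeomorphism $\theta$ of $I$, lift $g$ between consecutive values by
$$(1-u)h_q(x)+u\,h_{q+1}(x)\;\mapsto\;(1-\theta(u))h_q(gx)+\theta(u)h_{q+1}(gx).$$
On the two unbounded intervals, scale the distance from the endpoint by a constant $c>0$.

This is a triangular homeomorphism of $E_i$ which preserves every cell. If two points of one cell have projections matched by $g$, then $\theta$ and $c$ can be chosen to match the points. By downward induction on $i$, followed by lifting to $E_1$, any two points of a cell lie in the same $G$-orbit. So orbits are unions of cells, which proves the first claim.

We prove the second claim by downward induction, together with the following property:

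> (∗) Each point in the closure of an orbit has arbitrarily small neighbourhoods which meet the orbit in a connected set.

An orbit above $O$ meets a fibre in a semilinear set. The stabiliser of the base point acts transitively on this set by increasing homeomorphisms, which must fix its finitely many boundary points. The set is therefore a point or an open interval. Since $G$ is transitive on $O$, we obtain semilinear functions $a_1<\dots<a_r$ on $O$ whose graphs and bands are the orbits.

On each cell of $O$, the function $a_q$ is one of the linear functions $h$, which gives the bound. A cell of maximal dimension is open in $O$, so $a_q$ is continuous at some point of $O$. By equivariance it is continuous on all of $O$. At a point of $\overline O$, its set of cluster values is finite and non-empty, and is connected by (∗). Hence $a_q$ extends continuously to $\overline O$.

Property (∗) passes immediately to the graphs. Let $(c,x)$ lie in the closure of the band between $a_q$ and $a_{q+1}$, allowing infinite endpoints, and let $\varepsilon>0$. Choose a small neighbourhood $N$ of $x$ such that $N\cap O$ is connected and, on this set,
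$$\max(a_q,c-\varepsilon)<\min(a_{q+1},c+\varepsilon).$$
The band meets $(c-\varepsilon,c+\varepsilon)\times N$ in the region between these two continuous functions, which is connected. ∎

Let $\mathrm{Aut}(B)$ be the set of germs along $B\times0$ of triangular PL maps $\varphi$ to $\mathbb R^n$ with $m(\varphi(b,x))=m(x)$. Such a germ satisfies $\varphi(b,0)=0$.

**Proposition 3.1.2** (Rigidity). *Every $\varphi\in\mathrm{Aut}(B)$ is joined to the identity by an element of $\mathrm{Aut}(B\times I)$. Hence every element of $\mathrm{Aut}(\partial\Delta^q)$ extends over $\Delta^q$.*

*Proof.* We first show that $\varphi$ preserves $G$-orbits near $B\times0$. Take $b_0\in B$ as the origin of the parameter space. Being PL, $\varphi$ agrees near $(b_0,0)$ with a positively homogeneous map $\Phi:T\times\mathbb R^n\to\mathbb R^n$, where $T$ is the tangent cone of $B$. By scaling, $\Phi$ is triangular and preserves $m$. As $x_i\to\pm\infty$,
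$$\Phi_i(b,x_i,x_{>i})/|x_i|\;\longrightarrow\;\Phi_i(0,\pm1,0),$$
and this limit is non-zero with sign $\pm$. So each $\Phi_b$ is surjective, and lies in $G$. Compactness of $B$ gives the claim.

We now construct the components $\psi_n,\dots,\psi_1$ of the homotopy in turn, ensuring that $\psi_{\ge i}$ preserves the orbits in $E_i$. Suppose $\psi_{>i}$ is defined on $B\times I\times N$, for a cube $N$ about $0\in E_{i+1}$. After shrinking $N$, there is $\varepsilon>0$ such that $\varphi_{\ge i}$ is defined and preserves orbits on $[-\varepsilon,\varepsilon]\times N$, and $C|x|<\varepsilon$ on $N$.

Let $S\subseteq[-\varepsilon,\varepsilon]\times N$ be the union of the graph orbits over $N$. For $x\in S$, the orbit of $x$ has a unique point above $\psi_{>i}(b,s,x_{>i})$. Define $\psi_i(b,s,x)$ to be its $i$-th coordinate.

The closure of a graph orbit is $G$-invariant, and is the graph of a continuous function $a_q$ on $\overline O$. It therefore consists of graph orbits, and on it $\psi_i=a_q\circ\psi_{>i}$. It follows that $S$ is a polyhedron and that $\psi_i$ is PL on $B\times I\times S$. This function is strictly increasing in $x_i$. It equals $\varphi_i$ at $s=0$ and $x_i$ at $s=1$.

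Use these last two formulae on all of $[-\varepsilon,\varepsilon]\times N$ at $s=0,1$, and extend by Lemma 1.2.2. The extension is strictly increasing and preserves the graph orbits, so it also preserves the bands. At the end of the induction $\psi$ preserves the orbits in $\mathbb R^n$, and hence preserves $m$.

For the last statement, use the homotopy on a collar of $\partial\Delta^q$, and the identity on the rest. ∎

## 3.2 Straightening

**Definition 3.2.1.** A section of $\mathbf D_p$ is *straight* if there is $\varepsilon>0$ such that $\ell(b,x+y)=m_\alpha(y)$ whenever $(b,x)\in Q$ is a vertex with label $\alpha$ and $|y|<\varepsilon$.

Straight sections have gluing and are preserved by simplicial operators. They define a subobject $D_n^{\mathrm{st}}(\Sigma)\subseteq D_n(\Sigma)$.

**Proposition 3.2.2.** *The inclusion $D_n^{\mathrm{st}}(\Sigma)\to D_n(\Sigma)$ is a levelwise weak equivalence.*

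*Proof.* Take a section $(t,\ell)$ over $B$ which is straight over $A$, and let $V\to B$ be its covering of vertices. For $v=(b,x)\in V$, put $\ell_v(y)=\ell(b,x+y)$. The label of $v$ is locally constant, and we write $m$ for its model.

We first find a single chart $\varphi$ near $V\times0$, with $\ell_v=m\circ\varphi_v$, which is the identity over $A$. Triangulate $V$, with the part over $A$ as a subcomplex, so finely that each simplex $\sigma$ carries a chart $\chi$. If $\varphi$ is defined on $\partial\sigma$, then $\varphi\circ\chi^{-1}\in\mathrm{Aut}(\partial\sigma)$. Extend this by Proposition 3.1.2 and compose with $\chi$. Induction over the simplices gives $\varphi$.

Choose $\varepsilon$ such that $\varphi$ is a chart on $V\times[-\varepsilon,\varepsilon]^n$ and is the identity there over $A$. We also require the $\varepsilon$-cubes about the vertices in each fibre to miss each other and the walls.

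Next choose $r_1,\dots,r_n\in(0,\varepsilon)$, and put $R=\prod[-r_i,r_i]$, such that $Z_i(\ell_v)$ misses the collar
$$K_i=\{y\in R:|y_i|\ge r_i/2\}$$
for all $v$ and $i$. To see that this is possible, note that a point with $y_{>i}=0$ and $y_i\ne0$ is not in $Z_i(\ell_v)$, by Lemma 2.1.3(3). Once $r_i$ is chosen, compactness therefore gives the condition on $K_i$ for all sufficiently small $r_{>i}$.

Let $\delta\in(0,1)$ be less than the distance from $\varphi_v(K_i)$ to $Z_i(m)$, for all $v$ and $i$. Let $\lambda_i:[-r_i,r_i]\to I$ be PL, equal to 1 on $[-r_i/2,r_i/2]$, and zero near the endpoints. For $s\in[0,\delta]$ and $y\in R$, define
$$\lambda=\min\big(s,\lambda_1(y_1),\dots,\lambda_n(y_n)\big),\qquad \varphi^s_i=\mathrm{med}(\varphi_i-\lambda,\;y_i,\;\varphi_i+\lambda).$$

Suppose $m(\varphi^s(y))$ has dimension $k$. Since $|\varphi^s-\varphi|\le\delta$, the point $y$ lies in no $K_i$ with $i\le k$. So $\lambda$ is locally independent of $y_{\le k}$. It follows that $\varphi^s_{\le k}$ is locally triangular and that $\varphi^s_{>k}$ is locally independent of $y_{\le k}$. By Lemma 2.1.4, $m\circ\varphi^s$ is a diagram with parameters $(v,s)$.

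This diagram equals $\ell_v$ for $s=0$, near $\partial R$, and over $A$. It therefore extends by $\ell$ to a deformation of the section which is stationary over $A$.

A zero of $\varphi^s$ lies in the open box $R\setminus\bigcup K_i$. There $\lambda=s$, so $\varphi^s$ is triangular and its only zero is $y=0$. Hence no new vertices appear. Finally, $\varphi^\delta$ is the identity near $V\times0$, so the deformation ends at a straight section. ∎

## 3.3 Cutting

A diagram need not admit a single grid which separates it into elementary pieces. For instance, a braid of two strings in $\mathbb R^3$ may have no admissible wall between them in direction 2 until it has been sliced in direction 3. We therefore cut in one direction at a time.

**Definition 3.3.1.** Let $R$ be a box, and let $\ell$ be a diagram defined near $\{b\}\times R$.

- $R$ is *0-small* at $b$ if $\{b\}\times R$ contains no vertex, or if $\ell(b',x)=m_\alpha(x-v(b'))$ near $\{b\}\times R$, for some $n$-dimensional generator $\alpha$ and PL map $v$.
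- For $j\ge1$, $R$ is *$j$-small* at $b$ if finitely many hyperplanes $x_j=c$ cut it into boxes which are $(j-1)$-small at $b$. The intersection of each hyperplane with $\{b\}\times R$ must miss $Z_j(\ell)$. There may be no hyperplanes.

**Lemma 3.3.2.** *The following hold.*

1. *A box contained in a $j$-small box is $j$-small.*
2. *Being $j$-small is an open condition on the pair $(b,R)$.*
3. *For a straight section, $Q(b)$ is $n$-small at every $b$.*

*Proof.* The first two claims are clear for $j=0$. They follow in general by induction, keeping the cuts which lie strictly inside the $j$-th interval and using that $Z_j$ is closed.

For (3), write $Q(b)=\prod Q_i$. We show that $Q_{\le j}\times\{y\}$ is $j$-small for every $y\in Q_{>j}$. For $j=0$ this follows from straightness.

For $j>0$, each $Q_{<j}\times\{c\}\times\{y\}$ is $(j-1)$-small by induction. By (2) and compactness, every sufficiently fine subdivision of $Q_j$ gives $(j-1)$-small pieces. By Lemma 2.1.3(2), only finitely many points of $Q_{\le j}\times\{y\}$ lie in $Z_j$, so the cuts can be chosen to avoid them. ∎

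Let $\mathbf A^j_p(B)$ consist of the straight sections for which $Q(b)$ is $j$-small at every $b$. By the lemma, the realisations form a filtration by multisimplicial subobjects
$$A^0\subseteq A^1\subseteq\dots\subseteq A^n=D_n^{\mathrm{st}}(\Sigma).$$

**Proposition 3.3.3.** *Each inclusion $A^{j-1}\to A^j$ is a Segal equivalence.*

*Proof.* Fix $p_i$ for $i\ne j$, and regard $\mathbf A^{j-1}$ and $\mathbf A^j$ as presheaves of simplicial sets in the variable $p_j$. We first consider their stalks at a point $b\in B$.

A simplex of the stalk of $\mathbf A^j$ consists of a germ of a grid at $b$ and a straight germ of a diagram along $\{b\}\times Q(b)$. By openness, admissibility and smallness need only be imposed at $b$. Germs glue along walls, and $j$-small boxes are closed under juxtaposition along an admissible wall in direction $j$. This stalk is therefore the nerve of a category $\mathcal C$.

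A morphism $f$ of $\mathcal C$ has outer walls at germs $t_0\le t_1$, and is an identity exactly when these germs are equal. So no composite of non-identities is an identity.

Let $S$ be the class of morphisms whose box is $(j-1)$-small at $b$. It is closed under factors, and it contains the identities because walls contain no vertices. The stalk of $\mathbf A^{j-1}$ is $N_S\mathcal C$.

The category $\mathrm{Fact}(f)$ is the poset of finite chains of germs of admissible cuts from $t_0$ to $t_1$, ordered by inclusion. We claim that $\mathrm{Fact}_S(f)$ is weakly contractible. If $t_0(b)=t_1(b)$, then $f\in S$ and this poset has a least element.

Otherwise, take any finite subposet of $\mathrm{Fact}_S(f)$. Since $f$ is $j$-small, there is a chain $W\in\mathrm{Fact}_S(f)$ whose interior cuts are constants strictly between $t_0(b)$ and $t_1(b)$. By openness, we can move these constants so that they differ from the value at $b$ of every cut in the given chains. Germs with different values at $b$ are comparable. For each given chain $U$, the union $U\cup W$ is therefore a chain, and
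$$U\subseteq U\cup W\supseteq W$$
is a null-homotopy of the inclusion of the finite subposet. This proves the claim. By Lemma 1.1.2, the map on stalks is a Segal equivalence.

Now apply the Segal reflection $L$ over each polyhedron $B$, and realise:
$$\begin{array}{ccc}|\mathbf A^{j-1}|&\longrightarrow&|\mathbf A^j|\\ \downarrow&&\downarrow\\ |L\mathbf A^{j-1}|&\longrightarrow&|L\mathbf A^j|.\end{array}$$
The vertical maps are colimits of Segal equivalences. Segal spaces are closed under filtered colimits, so $L$ commutes with taking stalks. The bottom map is thus a levelwise equivalence by Lemma 1.2.3. Hence the top map is a Segal equivalence in the variable $p_j$, for all values of the other variables. ∎

# Chapter 4. Free higher categories

We now identify $A^0$ with a cell attachment, which gives the universal property. We then derive soundness and completeness, and the existence of presentations.

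## 4.1 The universal property

Let $\alpha$ have dimension $n\ge1$. Let $\mathbf G_{\alpha,p}$ be the presheaf of $p$-grids which are admissible for $m_\alpha$ and whose box contains the origin. The origin lies on no wall, so recording the signs of the $t^i_j$ gives a map
$$|\mathbf G_{\alpha,p}|\longrightarrow\textstyle\prod_i\mathrm{Surj}_\Delta([p_i],[1]).$$

**Lemma 4.1.1.** *This map is a weak equivalence.*

*Proof.* Fix the signs, so that the origin is interior to the box $Q$. Put
$$Y_i=Z_i(m_\alpha)\cap(\mathbb R^i\times Q_{>i}),$$
which is star-shaped about the origin. We claim that the grid is admissible exactly when the following holds for every $i$:

> $(\dagger_i)$ No point of $Y_i$ has its $i$-th coordinate equal to any $t^i_j$.

These conditions clearly suffice. Conversely, suppose the grid is admissible. Since $Z_i\subseteq Z_h$ for $h\le i$, the connected set $Y_i$ misses $\partial(Q_{\le i})\times Q_{>i}$. It is therefore contained in $Q$, and $(\dagger_i)$ follows.

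Condition $(\dagger_i)$ involves only $t^i,\dots,t^n$. As $Y_i$ is star-shaped, it is preserved when the entries of $t^i$ move away from zero. By Lemma 2.1.3(3), it holds whenever every $|t^i_j|$ exceeds $C$ times the largest absolute value of an entry of $t^{>i}$. In particular, admissible grids with the given signs exist.

Given a family of such grids over a polyhedron, choose $R_n$ larger than the absolute values of all its entries, and then choose $R_i>\max(1,C)R_{i+1}$. Move the entries of $t^1$ outwards at unit speed, stopping each at $\pm R_1$. Then move those of $t^2$ to $\pm R_2$, and continue in this way. All the conditions are preserved, and the resulting family is constant. Each fibre of the map is therefore contractible. ∎

Choose an admissible box about the origin for each generator $\alpha$ of dimension $n$. By the lemma, this is a contractible choice. It gives a map $\square^n\to D_n(\Sigma)$ which sends $\partial\square^n$ into $D_n(\Sigma_{<n})\simeq D_{n-1}(\Sigma)$.

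**Theorem 4.1.2.** *For every signature $\Sigma$ and every $n\ge1$, the following square is a pushout in $\mathrm{Cat}_n$:*
$$\begin{array}{ccc}\displaystyle\coprod_{\dim\alpha=n}\partial C_n&\longrightarrow&D_{n-1}(\Sigma)\\ \downarrow&&\downarrow\\ \displaystyle\coprod_{\dim\alpha=n}C_n&\longrightarrow&D_n(\Sigma).\end{array}$$

*Proof.* Form the levelwise pushout
$$P=D_n(\Sigma_{<n})\sqcup_{\coprod_\alpha\partial\square^n}\textstyle\coprod_\alpha\square^n.$$
It is taken along a monomorphism, so it is a homotopy pushout. The elements of $\square^n$ outside its boundary are the tuples of surjections, and so
$$P_p=D_n(\Sigma_{<n})_p\;\sqcup\;\coprod_\alpha\prod_i\mathrm{Surj}_\Delta([p_i],[1]).$$

The map $P\to D_n(\Sigma)$ lands in $A^0$. A section of $\mathbf A^0_p$ over a connected polyhedron either has no vertices, or is $m_\alpha(x-v(b))$ for a unique generator $\alpha$ and a unique section $v$ of the box. Translating the grid by $-v$ gives
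$$A^0_p\cong D_n(\Sigma_{<n})_p\;\sqcup\;\coprod_\alpha|\mathbb R^n\times\mathbf G_{\alpha,p}|,$$
where $\mathbb R^n$ denotes the presheaf of PL maps to $\mathbb R^n$. By Lemma 4.1.1, the map $P\to A^0$ is a levelwise weak equivalence.

By Propositions 3.3.3 and 3.2.2, the composite
$$P\to A^0\to\dots\to A^n\to D_n(\Sigma)$$
is a Segal equivalence. Its target lies in $\mathrm{Cat}_n$ by Theorem 2.2.5. Mapping into an arbitrary $X\in\mathrm{Cat}_n$ now gives the universal property of the pushout. ∎

**Corollary 4.1.3.** *Every signature $\Sigma$ determines a computad with $F_n\simeq D_n(\Sigma)$ for all $n$. Conversely, every computad arises from a signature, by equivalences which match the generators.*

*Proof.* The first statement is the theorem. For the second, let the generators of dimension 0 be the elements of $F_0$. Suppose $\Sigma_{<k}$ has been constructed, with $D_k(\Sigma_{<k})\simeq F_{k-1}$.

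By Proposition 2.3.1, each attaching map is represented by a boundary. By Proposition 2.3.2, it is homotopic to the boundary of a new generator. Adding these generators gives $D_k(\Sigma_{\le k})\simeq F_k$ by Theorem 4.1.2. ∎

## 4.2 Soundness and completeness

**Theorem 4.2.1.** *Let $F_n$ be the free $(\infty,n)$-category on any computad, let $\Sigma$ be a corresponding signature, and let $k\le n$.*

1. *Every map $\partial C_k\to F_n$ is represented by a boundary $\beta\in\mathrm{Bd}_k(\Sigma)$. The space of $k$-cells of $F_n$ with this boundary is equivalent to $\mathrm{Fill}(\beta)$.*
2. *Every such cell is represented by a $k$-diagram. Two diagrams with boundary $\beta$ represent equivalent cells with that boundary if and only if they are isotopic relative to $\beta$.*
3. *Let $X$ be any $(\infty,n)$-category. An interpretation in $X$ of the generators of dimension at most $n$, chosen dimension by dimension with the prescribed boundaries, extends to a functor $D_n(\Sigma)\to X$. The space of extensions is contractible.*

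*Proof.* By Theorem 2.2.5, the $k$-dimensional core of $F_n\simeq D_n(\Sigma)$ is $D_k(\Sigma)$. So (1) is Proposition 2.3.1. Statement (2) follows on taking components, as $\mathrm{Fill}(\beta)$ is a Kan complex. Statement (3) is Theorem 4.1.2, applied in each dimension. ∎

*Remark* 4.2.2. A triangular PL homeomorphism $\varphi$ of $\mathbb R^n$ which preserves the cube is joined to the identity, near the cube, by the maps $\mathrm{med}(x_i-s,\varphi_i,x_i+s)$. Diagrams related by such a *framed homeomorphism* therefore represent equivalent cells. It is up to framed homeomorphism that diagrams are classified combinatorially in [DD22]. For diagrams with product collars, reassociating a juxtaposition or deleting a constant layer is a framed homeomorphism, whereas interchange in general requires an isotopy. This is the sense in which the calculus is semistrict.

*Example* 4.2.3. Let $\Sigma$ have one generator of dimension 0, and a set of generators of dimension $n$ whose models are constant away from the origin. An $n$-diagram is then a labelled configuration of points in the open cube, and we recover the description of free $E_n$-algebras [May72].

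The composites of two distinct scalars form a space equivalent to $S^{n-1}$. For $n=2$, the two Eckmann-Hilton cells differ by a generator of $\pi_1S^1$. For $n=3$ they become equivalent as $S^2$ is simply connected, which accounts for the syllepsis constructed in [Ric24].

*Example* 4.2.4. Let $\Gamma$ be a pasting diagram in the sense of Catt. Attaching one cell for each variable gives a computad. For $n\ge\dim\Gamma$, its free $(\infty,n)$-category is the corresponding object of $\Theta_n$, whose spaces of cells are the sets of strict cells [BSP21].

By Theorem 4.2.1, two diagrams over $\Gamma$ with the same boundary and the same strict composite are related by a contractible space of isotopies. The equivalences which Catt postulates by its coherence rule are thus supplied by the geometry.

## 4.3 Presentations

An *$(\infty,\infty)$-category* is a sequence of objects $X^{(k)}\in\mathrm{Cat}_k$, each identified with the core of the next. By Theorem 2.2.5, the $D_k(\Sigma)$ form an $(\infty,\infty)$-category $D(\Sigma)$.

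Call a functor $Y\to X$ *surjective* if, for every $k\ge0$, the map
$$\mathrm{Map}(C_k,Y)\to\mathrm{Map}(\partial C_k,Y)\times_{\mathrm{Map}(\partial C_k,X)}\mathrm{Map}(C_k,X)$$
is surjective on components.

Let $\tau_n:\mathrm{Cat}_k\to\mathrm{Cat}_n$ be left adjoint to the inclusion, so that it inverts the cells above dimension $n$. Put $\tau_nY=\operatorname{colim}_k\tau_nY^{(k)}$. We call $\tau_nD(\Sigma)$ the $(\infty,n)$-category *presented* by $\Sigma$. Its generators above dimension $n$ act as relations and higher relations.

**Theorem 4.3.1.** *For every $(\infty,\infty)$-category $X$ there is a signature $\Sigma$ and a surjective functor $D(\Sigma)\to X$. If $X$ is an $(\infty,n)$-category, this functor induces an equivalence $\tau_nD(\Sigma)\simeq X$.*

*Proof.* Begin with one generator for each equivalence class of objects. Suppose $\Sigma_{<k}$ and a functor $D_k(\Sigma_{<k})\to X$ have been constructed. Choose a point in each component of
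$$\mathrm{Bd}_k(\Sigma_{<k})\times_{\mathrm{Map}(\partial C_k,X)}\mathrm{Map}(C_k,X).$$
For each point, add a generator with the chosen boundary using Proposition 2.3.2. By Theorem 4.1.2, the functor extends by sending this generator to the chosen cell. The new generators do not change $\mathrm{Bd}_k$ or the lower cores, so the resulting functor is surjective.

It remains to show that every surjective functor $f:Y\to X$ is inverted by every $\tau_n$. This is a general fact, for which one may compare [ORW26]. We use that $\mathrm{Cat}_k$ is the $\infty$-category of categories enriched in $\mathrm{Cat}_{k-1}$ [Hau15]. For $n\ge1$, the functor $\tau_n$ is then computed by applying $\tau_{n-1}$ to the hom-categories and completing [GH15], and $\tau_0Y$ is the classifying space of $\tau_1Y$. Surjectivity passes from $f$ to its functors on hom-categories.

We show by induction on $d$ that $\tau_0f$ is $d$-connected for every surjective $f$. For $d=0$, this is surjectivity on objects. For the inductive step, choose a set $S$ of objects of $Y$ which meets every equivalence class. Then $\tau_0Y$ is the realisation of the simplicial space
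$$[q]\mapsto\coprod_{s_0,\dots,s_q\in S}\;\prod_{i=1}^q\tau_0Y(s_{i-1},s_i).$$
The same holds for $X$, using the objects $f(s_i)$. The map between these simplicial spaces is a bijection in degree 0, and is $d$-connected in the other degrees by induction. Its realisation is therefore $(d+1)$-connected.

Thus $\tau_0f$ is an equivalence. By induction on $n$, each $\tau_nf$ is essentially surjective and fully faithful, and so is an equivalence. ∎

When $X$ is a weak $n$-category, so that the $n$-cells with a given boundary form a set, surjectivity gives a presentation in the familiar sense. Each cell whose boundary is represented by a diagram is itself represented by a diagram with that boundary. Two parallel $n$-diagrams have the same value exactly when there is an $(n+1)$-diagram from one to the other.

## 4.4 Future ideas

**Invertible generators** Our generators are directed, and in Theorem 4.3.1 any inverses are supplied by further generators. The tool homotopy.io also allows a generator to be marked as coherently invertible. We expect such signatures to describe localisations of free higher categories, but have not proved this.

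**Translation to type theory** Theorem 4.2.1 identifies manifold diagrams with the cells of free higher categories, and so suggests what a translation to and from $\mathrm{Catt}_{\mathrm{sua}}$ should preserve. The nested cuts of Lemma 3.3.2 resemble the syntax tree of a term. Turning them into an algorithm, and bounding the size of its output, is left to future work.
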